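\documentclass[a4paper,10pt]{amsart}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Mg}{\mathcal{M}_g}
\newcommand{\Mgbar}{\overline{\mathcal{M}}_g}
\newcommand{\Gon}[1]{M^1_{g,#1}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\abs}[1]{\left| #1 \right|}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\PGL}{PGL}

\title{The Kodaira dimension of Severi varieties in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

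\begin{abstract}
We prove that the moduli space of irreducible nodal plane curves of degree $d$
and geometric genus $g$ is of general type for $(\frac13 + \eps) g \leq d \leq
\frac23 g + 2$ and $g \geq g_0(\eps)$. In particular, the Severi variety is not
unirational for any $d \geq (\frac13 + \eps) g$. We also obtain non-unirational
components of Hilbert schemes of curves in $\P^r$ for Brill--Noether numbers
down to $-(1 - \eps) g$. The proof combines a determinantal bound for the
canonical class, test curves in Hurwitz spaces, and the divisors of small slope
found by Bakker and Grushevsky.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}
Severi showed that the moduli space $M_g$ is unirational for $g \leq 10$ by
representing a general curve as a nodal plane curve whose nodes can be chosen
freely. An irreducible plane curve of degree $d$ can have $\nu \leq
\binom{d-1}{2}$ nodes in general position as long as $3 \nu \leq d (d + 3) / 2$
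and $(d,\, \nu) \neq (6,\, 9)$ (see \cite{bib:ac, bib:treger}). The family of
all such curves is then unirational. This forces the genus to be at least about
$d^2 / 3$. For smaller genus the nodes are in special position, and one can ask
whether the family still has a rational parametrization. The objects in
question are the following.

\begin{definition}
The \emph{Severi variety} $V_{d,g} \subseteq \abs{\O_{\P^2}(d)}$ is the locus of
irreducible nodal curves of degree $d$ and geometric genus $g$. We denote by
$W_{d,g}$ its quotient by $\PGL_3$, which is well defined up to birational
equivalence.
\end{definition}

By a theorem of J.~Harris \cite{bib:harris}, $V_{d,g}$ is irreducible of
dimension $3d + g - 1$. For $d \geq \frac23 g + 2$ it dominates $M_g$, which is
of general type for $g \geq 24$ \cite{bib:harris-mumford, bib:eisenbud-harris},
so in that case it is not unirational. For $d \leq \frac23 g + 2$, E.~Sernesi
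\cite{bib:sernesi} showed that $W_{d,g}$ is generically finite over a subvariety
of $M_g$ of codimension $2g + 6 - 3d$. Here the Kodaira dimension of $M_g$ gives
no information.

Our main result, Theorem \ref{thm:severi}, says that for every $\eps > 0$ and
all $g \geq g_0(\eps)$,
\begin{equation}
\label{eq:main}
W_{d,g} \text{ is of general type whenever } \Big( \frac13 + \eps \Big) g \leq
d \leq \frac23 g + 2.
\end{equation}
Hence $V_{d,g}$ is not unirational, or even rationally connected, for any $d
\geq (\frac13 + \eps) g$. In terms of the Brill--Noether number $\rho = g - (r +
1)(g - d + r)$ with $r = 2$, this is the range $\rho \geq -(1 - o(1)) g$. In the
same range and for each $r \geq 3$, Theorem \ref{thm:hilbert} gives a component
of the Hilbert scheme of smooth curves in $\P^r$ that has the expected dimension
and whose image in $M_g$ is of general type.

Both statements are deduced from Theorem \ref{thm:general}: in large genus,
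every subvariety of $M_g$ of dimension at least $(2 + \eps) g$ that passes
through a general curve of gonality $\lceil \eps g \rceil$ is of general type.
The loci to which we apply it have codimension up to $(1 - o(1)) g$. By
comparison, the hyperelliptic locus has codimension $g - 2$ and is unirational.
Our method says nothing about Severi varieties whose genus lies between $3d$ and
about $d^2 / 3$.

The closest earlier result is due to G.~Farkas \cite[Corollary
1.4]{bib:farkas}, who proved that no subvariety of $M_g$ of codimension at most
$(g - 1) / 1250$ is uniruled. For Severi varieties this covers the degrees $d
\geq (\frac23 - \frac{1}{3750}) g + O(1)$. An essential input for us is the
theorem of B.~Bakker and S.~Grushevsky \cite{bib:bakker-grushevsky} that the
slope of $\Mgbar$ tends to zero. Their divisors come from a dimension count, and
they may well contain the loci we are interested in. We get around this by
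bounding the multiplicity of an \emph{arbitrary} effective divisor along a
gonality locus. The bound is good enough that the leading Taylor coefficient of
a divisor of small slope again has small slope.

The plan of the paper is the following. Section \ref{sec:preliminaries} lists
the results we quote and sets up a pushdown argument, which turns sections of
vector bundles into pseudoeffective classes. In Section \ref{sec:canonical} we
bound from below the canonical class of any subvariety of $M_g$ of dimension at
least $(2 + \eps) g$. The multiplicity bound is obtained in Section
\ref{sec:test_curves} from test curves and an inequality between Hurwitz
numbers. Section \ref{sec:general_type} combines the two bounds and applies them
to curves in projective space.

\subsection*{Notation}
We work over $\mathbb{C}$ and assume $g \geq 3$. Varieties are irreducible, and
a variety is of general type if its smooth projective models are. We write $\Mg
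\subseteq \Mgbar$ for the moduli stacks and $M_g \subseteq \overline{M}_g$ for
their coarse spaces. Bundles and divisor classes on $\Mgbar$ keep their names
when pulled back to the base of a family. A cycle class of codimension one on a
normal projective variety is \emph{pseudoeffective} if it is numerically a limit
of effective $\mathbb{Q}$-cycles.

If $D$ is an effective divisor on $\Mgbar$ and $C$ is a smooth curve, then
$\mult_C D$ is the order of vanishing of a local equation of $D$ at the origin
of the deformation space of $C$. This is an upper semicontinuous function on
$M_g$.

\section{Preliminaries}
\label{sec:preliminaries}

\subsection{Divisor classes on $\Mgbar$}
\label{ssec:classes}
The following facts can be found in \cite{bib:acg, bib:harris-mumford}. Let
$\pi$ be the universal curve, $\lambda$ the Hodge class and $\delta$ the total
boundary divisor. The line bundle $\omega_\pi$ is nef, and so is $\kappa :=
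\pi_*(c_1(\omega_\pi)^2) = 12 \lambda - \delta$. The class $\lambda$ is big on
every subvariety of $\overline{M}_g$ that meets $M_g$. The bundle of quadratic
differentials $\F := \pi_* \omega_\pi^2$ satisfies
\begin{equation*}
\F \cong \Omega_{\Mgbar}(\log \delta), \qquad c_1(\F) = \kappa + \lambda.
\end{equation*}
There is a projective scheme, finite and surjective over $\overline{M}_g$, whose
map to $\overline{M}_g$ is induced by a family of stable curves. The curves with
a non-trivial automorphism form a subset of $M_g$ of dimension $2g - 1$.

By \cite[Theorem 1.1]{bib:bakker-grushevsky}, the class $s \lambda - \delta$ is
$\mathbb{Q}$-effective for some $s = O((\log g)^{-2})$. Substituting $12 \lambda
= \kappa + \delta$ gives the form in which we use this result.

\begin{theorem}[Bakker--Grushevsky]
\label{thm:bg}
For all large $g$ there is a positive rational number $a_g = O((\log g)^{-2})$
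such that a positive multiple of $a_g \kappa - \delta$ is the class of an
effective divisor on $\Mgbar$.
\end{theorem}

\subsection{Gonality loci and Hurwitz numbers}
\label{ssec:hurwitz}
Let $\Gon{k} \subseteq M_g$ be the locus of curves with a non-constant map of
degree at most $k$ to $\P^1$. It is closed and irreducible of dimension $\min(3g
- 3,\, 2g + 2k - 5)$, and it is dominated by the irreducible Hurwitz space of
simply branched covers of degree $k$ (see \cite{bib:ac, bib:acg}). If $k \leq
g/2$ and $\alpha \colon C \to \P^1$ is a general such cover, then $h^0(\alpha^*
\O(j)) = \max(j + 1,\, jk - g + 1)$ for $j \geq 0$ by a theorem of E.~Ballico
\cite{bib:ballico}. In particular,
\begin{equation}
\label{eq:ballico}
H^1(C,\, \alpha^* \O(j)) = 0 \qquad \text{for } j (k - 1) \geq g.
\end{equation}

The \emph{Hurwitz number} $H_{g,k}$ counts connected covers of $\P^1$ of degree
$k$ that are simply branched over $2g + 2k - 2$ given points, each weighted by
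the inverse of its number of automorphisms. For $k \geq 3$ all weights are $1$,
because the monodromy group is $S_k$. The series $H(y) = \sum_{g \geq 0,\, k
\geq 1} H_{g,k}\, z^{2g-2} \exp(ky) / (2g + 2k - 2)!$ satisfies the \emph{Toda
equation}
\begin{equation}
\label{eq:toda}
z^2 H''(y) = \exp \big( y + H(y + z) + H(y - z) - 2 H(y) \big),
\end{equation}
which was predicted by R.~Pandharipande \cite{bib:pandharipande} and proven by
A.~Okounkov \cite{bib:okounkov}.

\subsection{Pushdowns and leading terms}
\label{ssec:pushdown}
Let $\C \to Y$ be a family of stable curves of genus $g$ over a normal
projective variety, with smooth general fiber. Denote by $\Pi \colon \C^m \to Y$
its $m$-th fiber power and by $\omega_j$ the relative dualizing sheaf of the
$j$-th factor. For a line bundle $M$ on $Y$, a non-zero section $s$ of $M
\otimes \F^{\otimes m}$ is the same as a non-zero section of $\Pi^* M \otimes
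\omega_1^2 \otimes \dots \otimes \omega_m^2$.

Let $P \subseteq Y$ be a prime divisor and $C_0$ the fiber over a general point
of $P$. The local branches of $\Pi^{-1}(P)$ correspond to $m$-tuples $(Z_1,\,
\dots,\, Z_m)$ of irreducible components of $C_0$. Choose the $Z_j$
independently, a component $Z$ having probability $\deg(\omega_{C_0}|_Z) / (2g -
2)$. We denote by $w_P(s)$ the expected order of vanishing of $s$ along the
chosen branch. It is at least the order of $s$ along $P$ as a section of $M
\otimes \F^{\otimes m}$.

The next lemma is the usual pushdown against cotangent classes (compare
\cite[Lemma 2.7]{bib:bakker-grushevsky}), with the vertical part of the divisor
taken into account.

\begin{lemma}
\label{lem:pushdown}
The class $M + \frac{m}{g - 1} \kappa - \sum_P w_P(s) P$ is pseudoeffective on
$Y$.
\end{lemma}
\begin{proof}
The scheme $\C^m$ is integral and flat over $Y$. Remove from the divisor of $s$
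all components that do not dominate $Y$. What remains is effective, so its
intersection with the nef classes $\omega_1,\, \dots,\, \omega_m$ pushes forward
to a pseudoeffective class. We have
\begin{equation*}
\Pi_* \Big( \big( \Pi^* M + 2 \textstyle\sum_j \omega_j \big) \cdot \omega_1
\cdots \omega_m \Big) = (2g - 2)^m M + 2m (2g - 2)^{m-1} \kappa.
\end{equation*}
The degree of $\omega_1 \cdots \omega_m$ on $Z_1 \times \dots \times Z_m$ is
$\prod_j \deg(\omega_{C_0}|_{Z_j})$, so the removed components contribute $(2g -
2)^m \sum_P w_P(s) P$. Subtract this and divide by $(2g - 2)^m$.
\end{proof}

When $Y$ maps into a divisor, we differentiate the equation of the divisor until
it no longer vanishes on $Y$. This device is familiar from the theory of
Seshadri constants \cite{bib:ekl}.

\begin{lemma}
\label{lem:leading_term}
Let $D$ be an effective divisor on $\Mgbar$, and let $m = \mult_{C_y} D$ for the
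fiber $C_y$ over a general point $y \in Y$.
\begin{enumerate}
\item The class $D + \frac{m}{g - 1} \kappa$ is pseudoeffective on $Y$.
\item If $Y$ is a curve, the degree of this class is at least $\sum_y
(\mult_{C_y} D - m)$, where the sum runs over all $y$ for which $C_y$ is smooth.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\phi \colon Y \to \Mgbar$ be the moduli map. On a chart of $\Mgbar$, let
$f$ be an equation of $D$ and let $\xi_1,\, \dots,\, \xi_m$ be vector fields
tangent to the boundary, that is, sections of $\F^\vee$. All derivatives of $f$
of order less than $m$ pull back to zero on $Y$. Therefore the regular function
$\phi^*(\xi_1 \cdots \xi_m f)$ is $\O$-linear in each $\xi_i$, and it gets
multiplied by $\phi^* u$ when $f$ is multiplied by a unit $u$. These functions
thus define a section $s$ of $\O(D) \otimes \F^{\otimes m}$ on $Y$.

Over $\Mg$ the $\xi_i$ are arbitrary vector fields, so $s \neq 0$ by the choice
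of $m$. If $C_y$ is smooth, then $\xi_1 \cdots \xi_m f$ vanishes to order at
least $\mult_{C_y} D - m$ at $\phi(y)$, and hence so does $s$ at $y$. Both
claims now follow from Lemma \ref{lem:pushdown}.
\end{proof}

\section{Estimation of the canonical class}
\label{sec:canonical}
Fix $0 < \eps < 1$, and let $V \subseteq M_g$ be a subvariety of dimension at
least $(2 + \eps) g$. Its codimension $c$ then satisfies
\begin{equation}
\label{eq:codimension}
c \leq (1 - \eps)(g - 1).
\end{equation}
We choose a smooth dense open subset $V^0 \subseteq V$ consisting of curves
without automorphisms, and a smooth projective compactification $X$ of $V^0$
that maps to $\overline{M}_g$ and for which $E := X \setminus V^0$ is a normal
crossing divisor. We also choose a finite cover $\tau \colon Y \to X$, with $Y$
normal, over which the family of curves on $V^0$ extends to a family $\C \to Y$
of stable curves.

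We will bound $K_X + E$ by taking the determinant of a map between two vector
bundles of rank $3g - 3$. To remove $E$ from the resulting bound, we need to
control the monodromy automorphisms along its components. As in \cite[Section
3]{bib:farkas}, we play off their eigenvalues against the order of contact with
the boundary.

Let $\sigma$ be an automorphism of a stable curve $C$. We call a component of
$C$ \emph{moved} if $\sigma$ does not fix it pointwise. The \emph{rotation
order} of a branch at a node is the order of the group by which its stabilizer
in $\langle \sigma \rangle$ acts on its tangent line. An eigenvalue $\exp(2 \pi
i \theta)$ with $0 \leq \theta < 1$ is called \emph{large} if $\theta \geq
1/100$.

\begin{lemma}
\label{lem:eigenvalues}
Suppose that $C$ has $\nu$ nodes and that $\omega_C$ has total degree $\eta$ on
the moved components.
\begin{enumerate}
\item At least $\eta / 2 - 2 \nu - 1$ eigenvalues of $\sigma^*$ on $H^0(C,\,
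\omega_C^2)$, counted with multiplicity, are large.
\item If every node has a branch of rotation order greater than $R \geq 1$, then
$\eta \geq R \nu / 85$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Gamma$ be the normalization of the union of one orbit of moved components,
and let $L$ be the pullback of $\omega_C$ to $\Gamma$. Put $\eta_\Gamma := \deg
L$, and let $n \geq 2$ be the order of $\sigma$ on $\Gamma$. The group
$\mathbb{Z} / n$ is abelian and permutes the components of $\Gamma$
transitively, so it acts freely away from finitely many points. Let $h$ be the
genus of the quotient, $p$ the number of orbits of points lying over nodes, and
$n_1,\, n_2,\, \dots$ the orders of the stabilizers of the remaining non-free
orbits. By the Riemann--Hurwitz formula,
\begin{equation*}
\eta_\Gamma / n = 2h - 2 + p + \sum_i (1 - 1 / n_i).
\end{equation*}
This number is positive by stability, and hence at least $1/42$ by Hurwitz's
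classical bound. It follows that
\begin{equation}
\label{eq:orbifold}
n \leq 42 \eta_\Gamma \qquad \text{and} \qquad pn \leq \eta_\Gamma + 2n \leq 85
\eta_\Gamma.
\end{equation}

An eigenspace of dimension $u \geq 1$ in $H^0(\Gamma,\, L^2)$ contains a
non-zero section vanishing on $u - 1$ given free orbits. Such a section is not
identically zero on any component, so $u \leq 2 \eta_\Gamma / n + 1$ (this is
the count used in \cite[Proposition 3.1]{bib:farkas}). Exactly $\lceil n / 100
\rceil$ of the $n$-th roots of unity are not large. The corresponding
eigenspaces thus have total dimension at most $\eta_\Gamma + 1$ if $n \leq 100$,
and at most $(2 \eta_\Gamma + n) / 50 \leq \eta_\Gamma$ if $n > 100$. By
Riemann--Roch, $h^0(\Gamma,\, L^2) \geq \frac32 \eta_\Gamma$. So there are at
least $\eta_\Gamma / 2 - 1$ large eigenvalues on $H^0(\Gamma,\, L^2)$.

There are at most $\nu + 1$ orbits $\Gamma$, and $H^0(C,\, \omega_C^2)$ is an
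invariant subspace of codimension at most $\nu$ in the corresponding space of
sections on the normalization of $C$. This proves (1).

A branch of rotation order greater than $R$ lies on some $\Gamma$, and its orbit
has fewer than $n / R$ elements. By \eqref{eq:orbifold}, $\Gamma$ carries at
most $85 \eta_\Gamma / R$ such branches. Summing over $\Gamma$ gives (2).
\end{proof}

\begin{proposition}
\label{prop:canonical}
Let $A := 10^9 \eps^{-2}$ and assume $\eps (g - 1) \geq 101$. Then $K_X -
\lambda + A \delta$ is pseudoeffective on $X$.
\end{proposition}
\begin{proof}
Restriction of one-forms from $\Mg$ to $V^0$ gives a surjection $\F \to \tau^*
\Omega_X(\log E)$ over $\tau^{-1}(V^0)$. Near a general point of a component $P$
of $\tau^{-1}(E)$ we have $\tau^* \Omega_X(\log E) = \Omega_Y(\log P)$, and the
map is the pullback of logarithmic forms along $Y \to \Mgbar$. It is therefore
regular in codimension one, and by normality on all of $Y$. Combining it with
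evaluation at $c$ points, we get a map
\begin{equation*}
\Phi \colon \Pi^* \F \to \Pi^* \tau^* \Omega_X(\log E) \oplus \omega_1^2 \oplus
\dots \oplus \omega_c^2
\end{equation*}
of bundles of rank $3g - 3$ on $\C^c$. In a $c$-dimensional space of quadratic
differentials on a smooth curve, no non-zero element vanishes at $c$ general
points. Hence $s := \det \Phi$ is not zero, and Lemma \ref{lem:pushdown} shows
that
\begin{equation*}
\tau^*(K_X + E) - \lambda - \Big( 1 - \frac{c}{g - 1} \Big) \kappa - \sum_P
w_P(s) P
\end{equation*}
is pseudoeffective on $Y$. Since $\kappa$ is nef and we can push forward along
$\tau$, it suffices to prove that
\begin{equation}
\label{eq:local_claim}
w_P(s) + A \ord_P(\delta) \geq e
\end{equation}
for every component $P$ of $\tau^{-1}(E)$, where $e$ is the ramification index
of $\tau$ along $P$. We may assume that $\ord_P(\delta) < e / A$.

Near a general point of $P$, with fiber $C_0$, there are analytic coordinates in
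which $\tau(t,\, y) = (t^e,\, y)$. Let $\zeta := \exp(2 \pi i / e)$. Over $t
\neq 0$ the family is pulled back from $V^0$, so $t \mapsto \zeta t$ lifts to an
automorphism $\sigma$ of the total space with $\sigma^e = 1$. By the uniqueness
of stable reduction, $\sigma$ extends over $t = 0$. Choose a local frame $q_1,\,
\dots,\, q_{3g-3}$ of $\F$ with $\sigma^* q_i = \zeta^{a_i} q_i$ and $0 \leq a_i
< e$. We write $\Phi$ as a matrix whose $i$-th column is the image of $q_i$,
using the invariant frame $dt / t,\, dy$ of $\tau^* \Omega_X(\log E)$.

Suppose first that $C_0$ is smooth and that $\sigma$ is the identity on it. Then
all $a_i$ are zero, and the $q_i$ map to invariant holomorphic one-forms on $Y$.
In such a form the coefficient of $dt / t$ is divisible by $t^e$. So $s$ is
divisible by $t^e$, and \eqref{eq:local_claim} holds.

In the remaining cases, let $\nu$ and $\eta$ be as in Lemma
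\ref{lem:eigenvalues} for the curve $C_0$, and let $N$ be the number of indices
$i$ with $a_i \geq e / 100$. Consider the branch of $\Pi^{-1}(P)$ given by
$(Z_1,\, \dots,\, Z_c)$. In the rows belonging to $\tau^* \Omega_X(\log E)$, the
$i$-th entry $f$ satisfies $\sigma^* f = \zeta^{a_i} f$, so it is divisible by
$t^{a_i}$. The same is true in the row belonging to $\omega_j^2$ if $Z_j$ is not
moved. Indeed, if $q_i$ vanishes to order exactly $l$ along $Z_j$, then $t^{-l}
q_i$ restricts to a non-zero meromorphic quadratic differential on $Z_j$ with
eigenvalue $\zeta^{a_i - l}$, which forces $l \equiv a_i \pmod e$.

Thus if $\mu$ of the $Z_j$ are moved, every term in the expansion of $\det \Phi$
vanishes to order at least $(N - \mu) e / 100$ along the branch. The expected
value of $\mu$ is $c \eta / (2g - 2)$, which is at most $(1 - \eps) \eta / 2$ by
\eqref{eq:codimension}. Lemma \ref{lem:eigenvalues} (1) now gives
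\begin{equation*}
w_P(s) \geq \frac{e}{100} \Big( \frac{\eps \eta}{2} - 2 \nu - 1 \Big),
\end{equation*}
and it remains to see that the bracket is at least $100$. If $\nu = 0$, then
$\eta = 2g - 2$, and this is our assumption on $g$.

Now let $\nu \geq 1$, and consider a node whose branches have rotation orders
$o_1$ and $o_2$. Over the disc on which $y$ is constant, the family has a local
equation $uv = t^l$ with $l \geq 1$. Let $G \subseteq \langle \sigma \rangle
\cong \mathbb{Z} / e$ be the subgroup fixing both branches. It acts on the
tensor product of their cotangent lines by the same character as on $t^l$, and
it acts faithfully on $t$. So the subgroup of $G$ acting trivially on both lines
has order dividing $l$, and $l \geq \abs{G} / (o_1 o_2)$. The orbit of the node
has at least $e / (2 \abs{G})$ elements, each of which contributes $l$ to
$\ord_P(\delta)$. Hence
\begin{equation*}
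\frac{e}{2 o_1 o_2} \leq \ord_P(\delta) < \frac{e}{A},
\end{equation*}
so one of $o_1$, $o_2$ exceeds $R := 2 \cdot 10^4 / \eps$. By Lemma
\ref{lem:eigenvalues} (2) we get $\eps \eta / 2 \geq 117 \nu$, and the bracket
is at least $115 \nu - 1 \geq 100$.
\end{proof}

\section{Test curves in the gonality loci}
\label{sec:test_curves}
In this section we bound the multiplicity of an effective divisor along
$\Gon{k}$ by descending induction on $k$. For the induction step we need curves
that sweep out $\Gon{k}$ and meet $\Gon{k-1}$ in a number of points comparable
to their degree. We use the families of J.~Harris and I.~Morrison
\cite{bib:harris-morrison}, with a single moving branch point. Throughout, we
write $b := 2g + 2k - 2$.

\begin{lemma}
\label{lem:family}
Let $k \geq 4$, and let $O \subseteq \Gon{k}$ be a dense open subset. There are
a family of stable curves over a smooth projective, possibly disconnected curve
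$B$ and a finite set $\Sigma \subseteq B$ with the following properties. The
general fiber over each component of $B$ lies in $O$, the fibers over $\Sigma$
lie in $\Gon{k-1}$, and
\begin{align*}
& \abs{\Sigma} \geq (b - 1)(k - 1) H_{g,k-1}, && \deg_B \kappa \leq
\frac{4g}{k} H_{g,k} + 2 \abs{\Sigma}.
\end{align*}
\end{lemma}
\begin{proof}
Fix general points $x_1,\, \dots,\, x_{b-1} \in \P^1$. The connected covers of
degree $k$ that are simply branched over these points and over one further point
$x$ are parameterized by an \'etale cover of $\P^1 \setminus \{ x_1,\, \dots,\,
x_{b-1} \}$ of degree $H_{g,k}$. Let $B$ be its smooth completion. As the $x_j$
are general, the general point of each component of $B$ gives a curve in $O$.

We extend the family of covers to a finite map $S \to B \times \P^1$. Let $z$ be
a coordinate centered at $x_j$. As $x$ approaches $x_j$, we keep the cover
constant outside a disc around $x_j$. Over the disc we use the following models
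for the sheets involved:
\begin{itemize}
\item $z = y_1^2$ and $z = t + y_2^2$, with $x = t$, if the two transpositions
are disjoint;
\item $z = y^2 (3t - 2y)$, with $x = t^3$, if they have one letter in common;
\item $y^2 = z (z - t)$, with $x = t$, if they are equal.
\end{itemize}
In each case $t$ is a local coordinate on $B$. In the second case this holds
because the other $b - 2$ transpositions generate $S_k$, so that the three
covers with a given value of $t^3$ are not isomorphic. The fibers of $S \to B$
are smooth, except in the third case, where the fiber has one node and $S$ has
an $A_1$ singularity.

Let $\Sigma$ be the set of points whose fiber is reducible and has a component
of genus $0$. The other component is then a smooth curve of genus $g$ that
covers $\P^1$ with degree less than $k$. All other fibers are stable. To obtain
points of $\Sigma$, choose an index $j$, a connected cover $C' \to \P^1$ of
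degree $k - 1$ simply branched over the $x_i$ with $i \neq j$, and a point of
$C'$ over $x_j$. Attach a copy of $\P^1$ at this point and deform by the third
model. Different choices give different points of $B$, which proves the first
inequality.

Let $\omega := \omega_{S/B}$, and let $L$ be the fiber of $S \to \P^1$ over a
general point $z_0$, so that $L^2 = 0$. The map $L \to B$ is simply branched
over the $H_{g,k}$ points where $x = z_0$ and is unramified elsewhere. Hence
$\omega \cdot L = H_{g,k}$ by adjunction. The class $k \omega - (2g - 2) L$ has
degree $0$ on the fibers of $S \to B$, so its square is at most $0$ by the Hodge
index theorem. This means that $\omega^2 \leq (4g - 4) H_{g,k} / k$.

The stable model is obtained by resolving the $A_1$ singularity over each point
of $\Sigma$ and then blowing down twice. Thus $\deg_B \kappa = \omega^2 + 2
\abs{\Sigma}$, which gives the second inequality.
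\end{proof}

To use these families we have to compare $H_{g,k}$ with $H_{g,k-1}$ when $k$ is
proportional to $g$. The next lemma is an analogue of the bounded ratio lemma of
T.~Budzinski and B.~Louf for triangulations \cite{bib:budzinski-louf}. As there,
we delete a vertex and count preimages.

\begin{lemma}
\label{lem:ratio}
For $k \geq 6$ we have $H_{g,k} \leq 64 \exp(120 g / k)\, b (b - 1) H_{g,k-1}$.
\end{lemma}
\begin{proof}
Put $t_{g,k} := k!\, k^2 H_{g,k} / (2g + 2k - 2)!$ and $U_k := \sum_g t_{g,k}
z^{2g} / k!$. With $q = \exp(y)$, equation \eqref{eq:toda} becomes
\begin{equation*}
\sum_{k \geq 1} U_k q^k = q \exp \Big( \sum_{k \geq 1} \sum_{\gamma \geq 0}
\frac{2 k^{2 \gamma} z^{2 \gamma}}{(2 \gamma + 2)!}\, U_k q^k \Big).
\end{equation*}
This is the recursion that describes a rooted tree by the subtrees attached to
its root. By the exponential formula,
\begin{equation}
\label{eq:trees}
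t_{g,k} = \sum_{(T, \gamma)} \prod_v \frac{2 \abs{v}^{2 \gamma(v)}}{(2
\gamma(v) + 2)!}.
\end{equation}
Here $T$ is a rooted tree on $\{ 1,\, \dots,\, k \}$, the product runs over its
non-root vertices, $\abs{v}$ is the number of descendants of $v$ including $v$
itself, and the $\gamma(v)$ are non-negative integers with sum $g$. We call the
product the \emph{weight} of $(T,\, \gamma)$.

Order the non-root vertices of $T$ by increasing $\abs{v}$, breaking ties by
labels, and let $v^+$ be the successor of $v$. Call $v$ \emph{eligible} if it is
neither the root nor the last vertex, and has at most one child. At most $(k -
1) / 2$ vertices have two or more children, so at least $(k - 3) / 2 \geq k / 4$
are eligible. For eligible $v$ put
\begin{equation*}
\beta(v) := \gamma(v) + \gamma(v^+) + \sum_x \frac{\gamma(x)}{\abs{x} - 1},
\end{equation*}
where $x$ runs over the proper ancestors of $v$ other than the root. Each $x$
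has $\abs{x} - 1$ proper descendants, so $\sum_v \beta(v) \leq 3g$. Hence at
least $k / 8$ eligible vertices satisfy $\beta(v) \leq K := 24 g / k$.

For such a vertex $v$ we modify $(T,\, \gamma)$ in two steps. First we replace
$(\gamma(v),\, \gamma(v^+))$ by $(0,\, \gamma(v) + \gamma(v^+))$. Since $\abs{v}
\leq \abs{v^+}$, this divides the weight by at most
\begin{equation*}
\frac{2\, (2 \gamma(v) + 2 \gamma(v^+) + 2)!}{(2 \gamma(v) + 2)!\, (2
\gamma(v^+) + 2)!} \leq \binom{2 \gamma(v) + 2 \gamma(v^+) + 2}{2 \gamma(v)}
\leq 4^{K+1}.
\end{equation*}
The factor belonging to $v$ is now $1$. Then we delete $v$, attach its child (if
any) to its parent, and relabel the vertices by $1,\, \dots,\, k - 1$,
preserving the order of the labels. This lowers $\abs{x}$ by one for every
proper ancestor $x$ of $v$. Allowing for the case that $v^+$ is one of them, the
weight is divided by at most $\exp(2 \beta(v)) \leq \exp(2K)$. Altogether we
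obtain a term of the sum \eqref{eq:trees} for $t_{g,k-1}$, and the weight has
dropped by a factor of at most $4 \exp(4K)$.

To recover $(T,\, \gamma,\, v)$ from this term, we choose the label of $v$ in
$k$ ways. We then insert $v$ as a leaf or in the middle of an edge, which can be
done in fewer than $2k$ ways. This determines $T$ and hence $v^+$, and there
remain at most $K + 1 \leq \exp(K)$ choices for $\gamma(v)$. Therefore
\begin{equation*}
\frac{k}{8}\, t_{g,k} \leq 2 k^2 \exp(K) \cdot 4 \exp(4K) \cdot t_{g,k-1}.
\end{equation*}
So $t_{g,k} \leq 64 k \exp(5K)\, t_{g,k-1}$, which implies the claim.
\end{proof}

\begin{proposition}
\label{prop:multiplicity}
Let $D$ be an effective divisor on $\Mgbar$ of class $a \kappa - a' \delta$ with
$a,\, a' \geq 0$, and let $m_k$ be its multiplicity at a general point of
$\Gon{k}$. Then for $5 \leq k \leq g$ we have
\begin{equation*}
a + \frac{m_k}{g - 1} \leq a \exp \big( \exp(130 g / k) \big).
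\end{equation*}
\end{proposition}
\begin{proof}
Denote the left hand side by $y_k$. For $6 \leq k \leq g$, take the family of
Lemma \ref{lem:family}, where $O$ is the set on which the multiplicity of $D$
equals $m_k$. Using Lemma \ref{lem:ratio} together with $b \leq 4g$ and $k - 1
\geq k / 2$, we find
\begin{equation*}
\frac{\deg_B \kappa}{\abs{\Sigma}} \leq 2048\, (g / k)^2 \exp(120 g / k) + 2
\leq \exp(130 g / k).
\end{equation*}
By semicontinuity, $D$ has multiplicity at least $m_{k-1}$ at every fiber over
$\Sigma$. We apply Lemma \ref{lem:leading_term} (2) to each component of $B$.
Since $\deg_B \delta \geq 0$, this gives
\begin{equation*}
\abs{\Sigma} (m_{k-1} - m_k) \leq y_k \deg_B \kappa,
\end{equation*}
and hence
\begin{equation*}
y_{k-1} \leq y_k \Big( 1 + \frac{\exp(130 g / k)}{g - 1} \Big).
\end{equation*}
As $\Gon{g} = M_g$, we have $y_g = a$. The claim follows by multiplying fewer
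than $g - 1$ of these inequalities.
\end{proof}

\section{Computation of the Kodaira dimension}
\label{sec:general_type}
We first treat arbitrary subvarieties of $M_g$ through a general $k$-gonal
curve. We then show that general $k$-gonal curves are limits of curves of degree
$d$ in $\P^r$, and finally deduce the results on Hilbert schemes and Severi
varieties.

\subsection{Subvarieties through a general $k$-gonal curve}

\begin{theorem}
\label{thm:general}
For every $0 < \eps < 1$ and all $g \geq g_0(\eps)$, there is an open subset $U
\subseteq M_g$ that meets $\Gon{k}$ for every $k \geq \eps g$ and has the
following property: every subvariety $V \subseteq M_g$ of dimension at least $(2
+ \eps) g$ that meets $U$ is of general type.
\end{theorem}
\begin{proof}
Let $D$ be an effective divisor of class $n (a_g \kappa - \delta)$ as in Theorem
\ref{thm:bg}, and let $k := \lceil \eps g \rceil$. In the notation of
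Proposition \ref{prop:multiplicity}, put
\begin{equation*}
U := \left\{ [C] \in M_g \,\big|\, \mult_C D \leq m_k \right\}.
\end{equation*}
This set is open. It meets $\Gon{k}$, and hence all larger gonality loci.

Given $V$, choose $\tau \colon Y \to X$ as in Section \ref{sec:canonical}. The
multiplicity of $D$ at a general point of $V$ is at most $m_k$, and $\kappa$ is
nef. So Lemma \ref{lem:leading_term} (1) and Proposition
\ref{prop:multiplicity} show that $y \kappa - \delta$ is pseudoeffective on $Y$,
and thus on $X$, where
\begin{equation*}
y := a_g \exp \big( \exp(130 / \eps) \big).
\end{equation*}
Since $\kappa = 12 \lambda - \delta$ and $\delta$ is effective on $X$, the class
$12 y \lambda - \delta$ is pseudoeffective as well. Now write
\begin{equation*}
K_X = (K_X - \lambda + A \delta) + A (12 y \lambda - \delta) + (1 - 12 A y)
\lambda.
\end{equation*}
The first summand is pseudoeffective by Proposition \ref{prop:canonical}. The
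constant $A$ depends only on $\eps$ and $a_g \to 0$, so $12 A y < 1$ for $g \geq
g_0(\eps)$. As $\lambda$ is big on $X$, so is $K_X$.
\end{proof}

\begin{remark}
The resulting bound $g_0(\eps)$ is very large. Since $a_g = O((\log g)^{-2})$,
the proof allows one to take $\eps = 130 / \log \log \log g$ for all large $g$.
\end{remark}

\subsection{Deformations of multiple covers}
For a non-constant map $f \colon C \to \P^r$ of degree $d$ from a smooth curve,
let $N_f := f^* T_{\P^r} / T_C$. If $H^1(N_f) = 0$, then the deformation space
of the pair $(C,\, f)$ is smooth with tangent space $H^0(N_f)$
\cite{bib:horikawa}, and it has the expected dimension $(r + 1) d - (r - 3)(g -
1)$. We call $f$ \emph{good} if $H^1(N_f) = 0$, the image of $f$ spans $\P^r$,
and $f$ is an embedding (for $r \geq 3$) or birational onto its image (for $r =
2$).

We obtain good maps by deforming a multiple cover of a rational curve in a
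normal direction, as one does when smoothing ribbons and ropes \cite{bib:fong,
bib:ggp}.

\begin{lemma}
\label{lem:deformation}
Let $e \geq r \geq 2$ and $3 \leq k \leq g / 2$, put $j := \big\lfloor \frac{(r
+ 1) e - 2}{r - 1} \big\rfloor$, and assume that $(j - 1)(k - 1) \geq g$. Then
for every $d \geq ek$, the locus $\Gon{k}$ lies in the closure of the set of
curves that have a good map of degree $d$ to $\P^r$.
\end{lemma}
\begin{proof}
Suppose first that $d = ek$. A general map $\iota \colon \P^1 \to \P^r$ of
degree $e$ is a non-degenerate immersion, birational onto its image, and an
embedding if $r \geq 3$. Its normal bundle $N$ is balanced \cite{bib:sacchiero,
bib:ran}, that is, a sum of copies of $\O(j)$ and $\O(j + 1)$. Let $\alpha
\colon C \to \P^1$ be a general cover of degree $k$ and genus $g$, and put $f :=
\iota \circ \alpha$. There is a surjection $N_f \to \alpha^* N$ with torsion
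kernel. By \eqref{eq:ballico} we therefore have $H^1(N_f) = 0$, and every $v \in
H^0(\alpha^* N)$ is the normal part of the derivative of a deformation $f_t
\colon C_t \to \P^r$ of $f$ over a disc.

By \eqref{eq:ballico} we even have $H^1(\alpha_* \alpha^* N (-1)) = 0$. So
$\alpha_* \alpha^* N$ is globally generated, and the restriction of $v$ to any
one fiber of $\alpha$ can be prescribed arbitrarily. View $v$ as a map from $C$
to the total space of $N$. It is then a condition of codimension $r - 1$ for $v$
to be constant on a given subscheme of length two of a fiber. These subschemes
form a one-dimensional family. Hence a general $v$ is an embedding if $r \geq
3$, and an embedding away from finitely many fibers if $r = 2$.

For $r \geq 3$, the maps $f_t$ lift to a map into the deformation of $\P^r$ to
the normal cone of $\iota(\P^1)$, and on the central fiber this lift is $v$.
Being a closed embedding is an open condition, so $f_t$ is an embedding for
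small $t \neq 0$. For $r = 2$ we argue in the same way after removing from
$\P^2$ the singular points of $\iota(\P^1)$ and the images of the exceptional
fibers, and find that $f_t$ is birational onto its image. The other two
conditions for being good are open and hold for $f$. This settles the case $d =
ek$.

It remains to show that a curve $C$ with a good map $f$ of degree $d$ is a limit
of curves with good maps of degree $d + 1$. Attach a general line $\ell$ at a
general point $p \in C$, obtaining a stable map $F \colon C \cup_p \ell \to
\P^r$. Its obstruction space is the cokernel of the map from the first order
deformations of $C \cup_p \ell$ to $H^1(F^* T_{\P^r})$. As $T_{\P^r}|_\ell$ is
globally generated, the latter group equals $H^1(f^* T_{\P^r})$. Since $H^1(N_f)
= 0$, already the space $H^1(T_C(-p))$ of deformations that preserve the node
surjects onto it. Hence the obstruction space vanishes and the node can be
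smoothed. By the same openness arguments as before, a nearby map with smooth
source is good. The stable model of $C \cup_p \ell$ is $C$, so we are done.
\end{proof}

\subsection{Hilbert schemes and Severi varieties}
Let $r \geq 2$ and $0 < \eps < 1$, and suppose that
\begin{equation}
\label{eq:range}
(r + 1) d \geq (r - 1 + \eps) g.
\end{equation}
This holds in particular if $\rho \geq -(1 - \eps) g$. We put
\begin{equation*}
\eps' := \frac{\eps}{10 r}, \qquad k := \lceil \eps' g \rceil, \qquad e :=
\lfloor d / k \rfloor.
\end{equation*}
For $g$ large in terms of $r$ and $\eps$, these numbers satisfy the hypotheses
of Lemma \ref{lem:deformation}. Indeed, $d \geq g / 3$ gives $e \geq r$.
Moreover $j - 1 \geq \frac{r + 1}{r - 1} (e - 2) \geq \frac{r + 1}{r - 1} (d / k
- 3)$, so that
\begin{equation*}
(j - 1)(k - 1) \geq \Big( 1 + \frac{\eps}{r - 1} \Big) \Big( 1 - \frac1k \Big) g
- 9k \geq g.
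\end{equation*}
We also have $\dim \Gon{k} = 2g + 2k - 5 \geq (2 + \eps') g$. Thus Theorem
\ref{thm:general}, applied with $\eps'$, shows that for large $g$
\begin{equation}
\label{eq:containing}
\text{every subvariety of } M_g \text{ that contains } \Gon{k} \text{ is of
general type.}
\end{equation}

\begin{theorem}
\label{thm:hilbert}
Let $r \geq 3$, $0 < \eps < 1$ and $g \geq g_0(r,\, \eps)$. For every $d$
satisfying \eqref{eq:range}, the Hilbert scheme of smooth connected
non-degenerate curves of degree $d$ and genus $g$ in $\P^r$ has a generically
smooth component of the expected dimension whose image in $M_g$ is of general
type and has dimension greater than $2g$. This component is not rationally
connected, and hence not unirational.
\end{theorem}
\begin{proof}
A good map gives a smooth point of the Hilbert scheme on a component of the
expected dimension. There are finitely many such components, and by Lemma
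\ref{lem:deformation} the closures of their images cover $\Gon{k}$. Since
$\Gon{k}$ is irreducible, one of these closures contains it, and is of general
type by \eqref{eq:containing}. A rationally connected variety cannot dominate a
variety of general type and positive dimension.
\end{proof}

The case $r = 2$ gives statement \eqref{eq:main}.

\begin{theorem}
\label{thm:severi}
Let $\eps > 0$, $g \geq g_0(\eps)$ and $d \geq (\frac13 + \eps) g$. Then the
image of $V_{d,g}$ in $M_g$ is of general type, and $V_{d,g}$ is neither
unirational nor rationally connected. If moreover $d \leq \frac23 g + 2$, then
$W_{d,g}$ is of general type, so its Kodaira dimension is $3d + g - 9$.
\end{theorem}
\begin{proof}
We may assume $\eps < 1$, and then \eqref{eq:range} holds with $r = 2$. The
integral plane curves of degree $d$ and geometric genus $g$ form an irreducible
family of dimension $3d + g - 1$ in which $V_{d,g}$ is dense \cite{bib:harris}.
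A good map to $\P^2$ is determined by its image and moves in a family of the
same dimension, so its general deformation has a nodal image. By Lemma
\ref{lem:deformation}, the closure $V$ of the image of $V_{d,g}$ in $M_g$
therefore contains $\Gon{k}$. It is of general type by \eqref{eq:containing},
which proves the first two claims.

For $d \leq \frac23 g + 2$ we have $\dim V = 3d + g - 9 = \dim W_{d,g}$ by
\cite{bib:sernesi}. So $W_{d,g}$ is generically finite over a variety of general
type, and is of general type itself.
\end{proof}

\end{document}
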